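\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\BB}{\mathcal B}
\newcommand{\VV}{\mathcal V}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[The WKB problem for generic spectral curves]
{Harmonic maps to buildings and\\ the WKB problem for generic spectral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a spectral curve of degree $n$ over a closed Riemann surface. We show that for almost every $\Sigma$, an equivariant harmonic map with spectral curve $\Sigma$ into the building of $GL_n$ is unique up to an automorphism of the building. It follows that in both the Hitchin and the Riemann--Hilbert WKB problems, the growth rates of parallel transport exist along every path and depend only on $\Sigma$. This proves, generically and in every rank, the conjecture of Katzarkov, Noll, Pandit and Simpson that a single harmonic map governs the two problems.
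MSC 58E20, 14H60, 34M60, 20E42
\end{abstract}

\maketitle

\section{Introduction}

The WKB method describes how solutions of a linear differential equation grow when a parameter in the equation becomes large. It applies as long as the local growth rates keep their order. When two of them cross, a term that was negligible may take over, and leading terms may cancel. For second order equations this is controlled by the trajectories of a quadratic differential. For equations of higher order, Stokes curves generate new Stokes curves where they meet \cite{bnr,gmn}, and on a closed surface the resulting pattern is typically dense.

Let $X$ be a closed Riemann surface of genus at least $2$, with universal cover $\tilde X$. A Higgs bundle $(E,\varphi)$ of rank $n\geq 2$ and degree $0$ has a \emph{spectral curve}
\[
\Sigma=\{\lambda\in T^*X:\det(\lambda-\varphi)=0\},\qquad \pi:\Sigma\to X .
\]
We also write $\lambda$ for the tautological $1$-form on $\Sigma$, and we put $\theta=-\re\lambda$. Away from the branch points, $\theta$ gives $n$ local closed forms $\theta_1,\dots,\theta_n$ on $X$. There are two standard families of flat connections with Hermitian metrics, indexed by $t>0$.
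\begin{itemize}
\item[(H)] The \emph{Hitchin family} is $\nabla_{h_t}+t\varphi+t\varphi^{*}$, where $h_t$ is the harmonic metric of $(E,t\varphi)$ \cite{hitchin,simpson}.
\item[(RH)] The \emph{Riemann--Hilbert family} is $\nabla+t\varphi$, where $\nabla$ is a holomorphic connection on $E$ and the metric is fixed.
\end{itemize}
For $p,q\in\tilde X$, let $\vec d_t(p,q)\in\R^n$ list the logarithms of the singular values of parallel transport from $p$ to $q$, in decreasing order. The \emph{WKB problem} asks for the behavior of $\vec d_t(p,q)/t$ as $t\to\infty$.

A smooth path $\gamma$ is \emph{non-critical} if it avoids the branch points and its sheets can be labeled so that $\theta_1(\dot\gamma)>\dots>\theta_n(\dot\gamma)$ at all times. For such paths the answer is known. It is classical for (RH), see \cite{knps}, and is due to Mochizuki \cite{mochizuki} for (H), following Collier and Li \cite{collier-li} in the cyclic case.

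\medskip
\noindent{\bf Theorem.} \emph{Let $\Sigma$ be reduced, and put $c=2$ for {\rm (H)} and $c=1$ for {\rm (RH)}. If $\gamma$ is a non-critical path from $p$ to $q$, then}
\begin{equation}\label{localwkb}
\lim_{t\to\infty}\frac{\vec d_t(p,q)}{ct}=\Big(\int_\gamma\theta_1,\dots,\int_\gamma\theta_n\Big).
\end{equation}

For arbitrary $p$ and $q$, one can pass to a limit along an ultrafilter and obtain a harmonic map from $\tilde X$ to a Euclidean building \cite{parreau2,knps,mochizuki,sagman-smillie}. A priori this map depends on the bundle, on the family and on the ultrafilter. Katzarkov, Noll, Pandit and Simpson \cite{knps} conjectured that one harmonic map, determined by $\Sigma$, controls the asymptotics of both families.

For $n=2$ the building is a tree, and the problem is well understood through the work of Wolf \cite{wolf}, Daskalopoulos, Dostoglou and Wentworth \cite{ddw}, and Ott, Swoboda, Wentworth and Wolf \cite{osww}. For $n=3$, the example of \cite{bnr} is treated in \cite{knps}, and a reduction procedure for general spectral curves is developed in \cite{kps}. Loftin, Tamburelli and Wolf \cite{ltw} computed the limit along rays of cubic differentials in the $SL_3(\R)$ Hitchin component. Sagman and Smillie \cite{sagman-smillie} extended Mochizuki's local estimates to arbitrary Higgs bundles. For a generic spectral curve with $n\geq3$, we know of no earlier proof that $\vec d_t(p,q)/t$ converges for all $p$ and $q$.

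We work under the following hypotheses.

\begin{definition}
A spectral curve is \emph{simple} if it is smooth and connected and each fiber of $\pi$ has at least $n-1$ points. It is \emph{non-resonant} if $\int_\gamma\theta\neq0$ for every non-zero $\gamma\in H_1(\Sigma,\Z)$ with $\pi_*\gamma=0$.
\end{definition}

Almost every point of the Hitchin base, for $GL_n$ or for $SL_n$, defines a simple non-resonant curve (Appendix~\ref{appB}). Our targets are the buildings $\BB(\K^n)$ of norms over a Hahn field $\K$ (Section~\ref{prelims}). Every valued field of residue characteristic zero embeds in such a field. The first result is a uniqueness theorem for harmonic maps in which the representation is allowed to vary.

\begin{theorem}\label{Main1}
Let $\Sigma$ be simple and non-resonant. Let $u,u':\tilde X\to\BB(\K^n)$ be harmonic maps with spectral curve $\Sigma$, equivariant for representations $\rho,\rho':\pi_1X\to GL_n(\K)$. Then $u'=\Psi\circ u$, where $\Psi$ is the automorphism of $\BB(\K^n)$ induced by a semilinear bijection of $\K^n$.
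\end{theorem}

In particular, the vector distance between $u(p)$ and $u(q)$ depends only on $\Sigma$, $p$ and $q$. We denote it by $\vec d_\Sigma(p,q)$.

\begin{theorem}\label{Main2}
Let $\Sigma$ be simple and non-resonant. For every family {\rm (H)} or {\rm (RH)} with spectral curve $\Sigma$, and all $p,q\in\tilde X$,
\[
\lim_{t\to\infty}\frac{\vec d_t(p,q)}{ct}=\vec d_\Sigma(p,q).
\]
The convergence is locally uniform. If $\vec\ell_t(\gamma)$ lists the logarithms of the moduli of the eigenvalues of the holonomy along $\gamma\in\pi_1X$, in decreasing order, then
\[
\lim_{t\to\infty}\frac{\vec\ell_t(\gamma)}{ct}=\lim_{m\to\infty}\frac{\vec d_\Sigma(p,\gamma^mp)}{m}.
\]
\end{theorem}

Thus, over almost every point of the $SL_n$ Hitchin base, every ray of Higgs bundles has the same limiting length spectrum as the ray in the Hitchin component.

\begin{remark}
The authors of \cite{knps} also conjecture the existence of a building that is initial among all harmonic maps with the given spectral curve, equivariant or not. We do not construct it. We also do not treat resonant curves, or give a closed formula for $\vec d_\Sigma$. The cyclic curves of \cite{ltw} are not simple, so that work and ours cover different cases.
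\end{remark}

\noindent{\sc Main ideas and outline.}
The plan resembles the work of Breiner and Mese \cite{breiner-mese} on harmonic maps to CAT($\kappa$) surfaces. They classify the Alexandrov tangent maps, show that non-degenerate tangent maps control the map off a discrete branch set, and assemble the local information by means of a winding number. For maps to buildings, there is again a short list of local models. The invariant that assembles them is now a class in the first cohomology of $\Sigma$.

\smallskip
{\sc Part I} (Sections~\ref{prelims} and~\ref{tangent}) is local. We find the two local models, and we show that the tangent map lies in a wall only at the branch points. Elsewhere, a local symmetry of the map must be diagonal up to an error that improves by a fixed factor $\kappa<1$.

{\sc Part II} (Sections~\ref{unique} and~\ref{wkb}) is global. Suppose that two maps are isomorphic up to an error $\delta$. The obstruction to replacing $\delta$ by $\kappa\delta$ is then a cohomology class on $\Sigma$. Non-resonance allows us to cancel this class by an automorphism of the field $\K$. Iteration proves Theorem~\ref{Main1}, and Theorem~\ref{Main2} follows by taking ultralimits.

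\smallskip
The expectation that a flat bundle is encoded by rank one data on $\Sigma$, of size given by the periods, is due to Gaiotto, Moore and Neitzke \cite{gmn}. See \cite{ionita-morrissey,nho} for constructions of this kind. Our proof does not use spectral networks. The gain of the factor $\kappa$ resembles the propagation arguments of microlocal sheaf theory, cf.~\cite{kuwagaki}. The use of non-critical paths to produce apartments is taken from \cite{knps}.

\section{Preliminaries}\label{prelims}

\subsection{Hahn fields}
Let $k$ be an algebraically closed field of characteristic zero. The \emph{Hahn field} $\K=k((T^\R))$ consists of the series $\sum c_sT^s$ with well-ordered support in $\R$. Its absolute value is $e^{-s_0}$, where $s_0$ is the least exponent. This field is spherically complete, and in particular complete. Every field with a non-Archimedean absolute value and residue characteristic zero embeds isometrically in a Hahn field \cite{kaplansky,poonen}. After enlarging $k$, any two such fields embed in the same one.

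For $0<\delta\leq1$, consider the multiplicative group
\[
\Gamma_\delta=\{y\in\K:|y|=1,\ |y-1|\leq\delta\}.
\]
An automorphism $\sigma$ of $\K$ is \emph{$\delta$-small} if it is isometric and $|\sigma(x)-x|\leq\delta|x|$ for all $x$. The next lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{galois}
Let $x_1,\dots,x_b\in\K^\times$ be such that the numbers $\log|x_j|$ are linearly independent over $\Q$. For any $y_1,\dots,y_b\in\Gamma_\delta$, there is a $\delta$-small automorphism $\sigma$ with $\sigma(x_j)=y_jx_j$ for all $j$.
\end{lemma}

\subsection{The building of norms}
We refer to \cite{parreau1,boucksom-eriksson} for the facts in this subsection. Let $V$ be a vector space of dimension $n$ over $\K$. A basis $(e_i)$ is \emph{orthogonal} for an ultrametric norm $N$ if $N(\sum x_ie_i)=\max|x_i|N(e_i)$. Any two norms $N,N'$ have a common orthogonal basis. The numbers $\log\big(N'(e_i)/N(e_i)\big)$, in decreasing order, form the \emph{vector distance} $\vec d(N,N')$.

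With the metric $|\vec d\,|$, the set $\BB(V)$ of norms is a Euclidean building. Its apartments are the sets of norms with a given orthogonal basis. Over a smaller field one considers the norms that admit an orthogonal basis. These extend to $\K$ without changing $\vec d$.

A norm induces norms on the exterior powers of $V$. A basis is orthogonal if and only if $N(e_1\wedge\dots\wedge e_n)=\prod N(e_i)$. Let $D_k(N,N')$ be the sum of the first $k$ entries of $\vec d(N,N')$. Then
\begin{equation}\label{Dk}
e^{D_k(N,N')}=\max_{\Lambda^kV\setminus0}\frac{N'}{N},\qquad
e^{(D_n-D_k)(N,N')}=\min_{\Lambda^{n-k}V\setminus0}\frac{N'}{N}.
\end{equation}
The function $D_n$ is additive.

\begin{lemma}\label{diamond}
Let $(e_i)$ be a common orthogonal basis of $N_0$ and $N_1$, ordered as in $\vec d(N_0,N_1)$. Suppose that $D_k(N_0,N_1)=D_k(N_0,N)+D_k(N,N_1)$. Then
\[
V=\langle e_1,\dots,e_k\rangle\oplus\langle e_{k+1},\dots,e_n\rangle
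\]
is orthogonal for $N$, and $\omega=e_1\wedge\dots\wedge e_k$ satisfies $N(\omega)=e^{D_k(N_0,N)}N_0(\omega)$.
\end{lemma}

\begin{proof}
Put $\omega'=e_{k+1}\wedge\dots\wedge e_n$. For the pair $(N_0,N_1)$, the vector $\omega$ attains the maximum in \eqref{Dk} and $\omega'$ attains the minimum. By the hypothesis, they do so for the pair $(N_0,N)$ as well. This gives the formula for $N(\omega)$, and also $N(\omega)N(\omega')=N(\omega\wedge\omega')$. Hence the union of $N$-orthogonal bases of the two summands is orthogonal.
\end{proof}

\subsection{Harmonic maps and $\Sigma$-maps}
From now on $\Sigma$ is simple. A continuous equivariant map $u:\tilde X\to\BB(\K^n)$ is the same thing as a local system $\VV$ of $\K$-vector spaces on $X$ with a continuous family of norms $|\cdot|_z$. We use both descriptions. Operator norms at $z$ are also written $|\cdot|_z$.

A \emph{splitting} of $\VV$ over a disk without branch points is a flat basis $(e_i)$, indexed by the sheets of $\Sigma$, which is orthogonal at every point and satisfies
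\[
d\log|e_i|=\theta_i .
\]

If $u$ is harmonic, then outside a closed set of Hausdorff dimension zero it maps locally into an apartment. This is due to Gromov and Schoen \cite{gromov-schoen} for locally finite buildings, and to Breiner, Dees and Mese \cite{bdm} in general. We say that $u$ \emph{has spectral curve $\Sigma$} if $\VV$ has a splitting near each point that lies neither in this singular set nor in the branch set. Limits of WKB families come with a different property.

\begin{definition}
A continuous equivariant map $u:\tilde X\to\BB(\K^n)$ is a \emph{$\Sigma$-map} if
\[
\vec d(u(p),u(q))=\Big(\int_\gamma\theta_1,\dots,\int_\gamma\theta_n\Big)
\]
for every non-critical path $\gamma$ from $p$ to $q$.
\end{definition}

We will see that the two notions agree.

\section{Tangent maps}\label{tangent}

\subsection{Propagation along paths}

\begin{lemma}\label{path}
Let $\gamma:[0,1]\to\tilde X$ be a smooth path, each point of which has a neighborhood with a splitting. Suppose that the $k$-th largest of the numbers $\theta_i(\dot\gamma)$ always exceeds the $(k+1)$-st, and let $\theta_I$ be the sum of the $k$ forms with the largest values. Then
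\[
D_k\big(u(\gamma(0)),u(\gamma(1))\big)=\int_\gamma\theta_I .
\]
\end{lemma}

\begin{proof}
For a non-zero flat section $\omega$ of $\Lambda^k\VV$, put
\[
m(s)=\log|\omega|_{\gamma(s)}-\int_{\gamma|[0,s]}\theta_I .
\]
Expand $\omega$ in a local splitting. Locally, $m$ is then the maximum of a constant (possibly $-\infty$) and finitely many strictly decreasing functions. So $m$ is non-increasing, and \eqref{Dk} gives one inequality.

Now take $\omega=\bigwedge_{i\in I}e_i$ for a splitting near $\gamma(0)$, so that $m$ is constant near $0$. Suppose that $m$ is constant on $[0,s_0]$, with $s_0>0$. In a splitting near $\gamma(s_0)$ the constant term must equal $m(s_0)$, since otherwise $m$ would decrease strictly near $s_0$. Thus $m$ stays constant beyond $s_0$. It is therefore constant on $[0,1]$, which gives the other inequality.
\end{proof}

\begin{proposition}\label{harmonic}
An equivariant harmonic map with spectral curve $\Sigma$ is a $\Sigma$-map.
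\end{proposition}

\begin{proof}
Move a non-critical path in a normal direction. The singular set has zero length, so almost every path in this family misses it. Apply Lemma~\ref{path} to these paths and use the continuity of $u$.
\end{proof}

\subsection{The local models}
Let $W$ be a small coordinate disk centered at $z_0\in X$, containing no branch point except possibly $z_0$. Let $G$ be the primitive of $\theta$ on $\pi^{-1}(W)$ that vanishes on $\pi^{-1}(z_0)$, and let $G_i$ be its branches.

Suppose that $z_0$ is a branch point, and let $\lambda_1,\lambda_2$ be the two sheets that meet. The quadratic differential $(\lambda_1-\lambda_2)^2$ has a simple zero. We may therefore take $W$ to be a round disk in a coordinate $\zeta$ for which
\[
G_{1},G_2=G_0\pm\re\zeta^{3/2},
\]
where $G_0$ is a harmonic function on $W$. Put $h=|\re\zeta^{3/2}|$. The zero set of $h$ divides $W$ into three closed sectors $S_1,S_2,S_3$.

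\begin{theorem}\label{model}
Let $\VV$ be a $\Sigma$-map and let $z_0\in X$. If $W$ is small enough, then one of the following holds.
\begin{enumerate}
\item[(i)] The point $z_0$ is not a branch point, and $\VV$ has a splitting over $W$ with $\log|e_i|=G_i$.
\item[(ii)] The point $z_0$ is a branch point, and there is a flat decomposition
\[
\VV|_W=P\oplus\K e_3\oplus\dots\oplus\K e_n,
\]
orthogonal at every point, with $\log|e_i|=G_i$ for $i\geq 3$. There are flat sections $s_1,s_2,s_3$ of $P$ with sum zero such that on $S_k$, for $l\neq k$, the basis $(s_k,s_l)$ is orthogonal and
\[
\log|s_k|=G_0-h,\qquad\log|s_l|=G_0+h .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a direction at $z_0$ on which distinct points of $\pi^{-1}(z_0)$ give distinct values of $\theta$. Take points $a$ and $b$ near $z_0$, on opposite sides of $z_0$, on the coordinate line with this direction. If $z\neq z_0$ is close enough to $z_0$, there is a smooth path from $a$ through $z$ to $b$ that avoids $z_0$ and is nearly parallel to the line. Let $(e_i)$ be an ordered common orthogonal basis of $u(a)$ and $u(b)$.

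Suppose that $z_0$ is not a branch point. Then these paths are non-critical, so every $D_k$ is additive along $u(a),u(z),u(b)$. By Lemma~\ref{diamond}, the basis $(e_i)$ is orthogonal at $z$, and
\[
\log|e_i|_z=\log|e_i|_a+\int_a^z\theta_i .
\]
This extends to $z_0$ by continuity. Rescaling the $e_i$ gives (i).

Now let $z_0$ be a branch point. By (i), Lemma~\ref{path} applies to the same paths for every $k$ except the one that separates the two ramified sheets. Lemma~\ref{diamond} then gives a decomposition into a plane $P$ and $n-2$ lines which is orthogonal near $z_0$. It also shows that the logarithm of the norm is $G_i$ on the lines and $2G_0$ on $\Lambda^2P$, up to constants.

At a nearby unbranched point, we may run the proof of (i) with a basis adapted to this decomposition. Hence $P$ has local splittings for the forms $\theta_1,\theta_2$.

The norms on $P$, up to scale, form a real tree. Let $v$ be the induced map from $W$ to this tree. Locally on $W\setminus\{z_0\}$, it is the composition of $2\re\zeta^{3/2}$ with an isometric embedding of an interval. In each sector the level sets of $h$ are connected. So $v$ maps $S_k$ onto a geodesic segment issuing from $v(z_0)$, with $d(v(z),v(z_0))=2h(z)$. The local description along the common edge of two sectors shows that their segments leave $v(z_0)$ in different directions.

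Extend the three segments to rays. Their ends are three lines in $P$, and these are pairwise orthogonal at $z_0$. Choose vectors $s_k$ in these lines with sum zero. They have equal norms at $z_0$, which we normalize to be $1$. On $S_k$ the basis $(s_k,s_l)$ is orthogonal, with $|s_l|/|s_k|=e^{2h}$ and $|s_k||s_l|=e^{2G_0}$. This proves (ii).
\end{proof}

We call $W$, together with these sections, a \emph{normal chart}. The lines $\K e_i$ and the plane $P$ are its \emph{blocks}. They correspond to the components of $\pi^{-1}(W)$. In case (ii), the pair $(s_k,s_l)$ and the $e_i$ form a splitting on any disk in $(S_k\cup S_l)\setminus\{z_0\}$. The logarithms of their norms are then the branches of $G$.

In a normal chart, $u$ takes values in an apartment or in a convex copy of $\R^{n-1}\times(\text{tripod})$. Its components are harmonic functions and the standard harmonic map to a tripod. Thus every $\Sigma$-map is harmonic with spectral curve $\Sigma$.

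\subsection{Non-degeneracy and symbols}
As in \cite{breiner-mese}, the \emph{Alexandrov tangent map} of $u$ at $z_0$ is obtained by projecting $u$ to the tangent cone at $u(z_0)$ and blowing up. By Theorem~\ref{model} it is the linear map $w\mapsto(\theta_1(w),\dots,\theta_n(w))$, with the $\theta_i$ evaluated at $z_0$.

Call it \emph{non-degenerate} if its image lies in no wall. This happens exactly when $z_0$ is not a branch point. At a branch point, the tripod component is homogeneous of order $3/2$ and is its own tangent map. Compare the maps that collapse sectors to rays in \cite{kuwert,breiner-mese}, and the study of orders in buildings in \cite{breiner-dees}.

A non-degenerate tangent map lies in only one apartment of the tangent cone, so a local symmetry of $u$ acts diagonally there. We need a quantitative form of this fact.

Fix a metric on $X$ and a compact set $X_0$ without branch points. Fix $r>0$ such that the disks $D(y,2r)$, $y\in X_0$, are embedded and contain no branch points. On these disks the forms $\theta_i-\theta_j$, $i\neq j$, do not vanish. By compactness there is $\kappa\in(0,1)$ such that
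\begin{equation}\label{kappa}
\sup_{z\in D(y,r)}\int_y^z(\theta_i-\theta_j)\geq\log\frac1\kappa\qquad(y\in X_0,\ i\neq j).
\end{equation}
Let $D=D(y,r)$ with $y\in X_0$, and suppose that $\VV$ has a splitting $e$ over $D$. For $0<\delta\leq1$, let $\Aut_\delta(D)$ be the group of flat linear automorphisms $A$ of $\VV|_D$ that are isometries and satisfy $|A-1|_z\leq\delta$ at every $z\in D$. The diagonal entries of such an $A$ in the basis $e$ are written $A_{ii}$.

\begin{lemma}\label{symbol}
Let $A\in\Aut_\delta(D)$.
\begin{enumerate}
\item[(a)] We have $A_{ii}\in\Gamma_\delta$. The class $[A]_i$ of $A_{ii}$ in $\Gamma_\delta/\Gamma_{\kappa\delta}$ is multiplicative in $A$ and does not depend on the splitting. If all $[A]_i$ are trivial, then $|A-1|_y\leq\kappa\delta$.
\item[(b)] Let $e'=eM$ be a second splitting over $D$. Then $|M_{ii}|=|e_i'|_y/|e_i|_y$. If $\sigma$ is $\delta$-small, then the automorphism with matrix $\sigma(M)M^{-1}$ in the basis $e$ lies in $\Aut_\delta(D)$, and its classes are those of $\sigma(M_{ii})/M_{ii}$.
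\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a matrix, regarded as a map from the span of one splitting $e'$ to the span of another splitting $e$. Then
\[
|B|_z=\max_{i,j}|B_{ij}|\frac{|e_i|_z}{|e_j'|_z},\qquad d\log\frac{|e_i|}{|e'_j|}=\theta_i-\theta_j .
\]
So by \eqref{kappa}, if $|B|_z\leq\epsilon$ throughout $D$, then the off-diagonal part of $B$ has norm at most $\kappa\epsilon$ at $y$.

Applying this to $A-1$ proves all of (a) except the independence of the splitting. Applying it to the isometry $M$ gives $M=\Delta+M'$, with $\Delta$ diagonal and $|M'|_y\leq\kappa$. Thus $\Delta$ is an isometry at $y$, which is the formula for $|M_{ii}|$. Moreover $|M^{-1}-\Delta^{-1}|_y\leq\kappa$. It follows that $M^{-1}(A-1)M$ and $\Delta^{-1}(A-1)\Delta$ differ by at most $\kappa\delta$ at $y$. This completes (a).

The matrix $\sigma(M)$ is also an isometry, and $|\sigma(M)-M|_z\leq\delta$ on $D$. Hence $\sigma(M)M^{-1}\in\Aut_\delta(D)$. Finally,
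\[
\sigma(M)M^{-1}-1=(\sigma(M)-M)M^{-1}
\]
differs from $(\sigma(\Delta)-\Delta)\Delta^{-1}$ by at most $\kappa\delta$ at $y$.
\end{proof}

We call $[A]=([A]_i)$ the \emph{symbol} of $A$. It is a function on $\pi^{-1}(y)$. By (a), it is unchanged when $A$ is conjugated by a flat linear isometry to another $\Sigma$-map. If $A$ and the splitting extend to $D(y,2r)$, then the symbol is locally constant on $\Sigma$ near $\pi^{-1}(y)$.

\section{Uniqueness for non-resonant curves}\label{unique}

Throughout this section, $\VV$ and $\VV'$ are $\Sigma$-maps.

\subsection{Patching approximate isomorphisms}
Lemma~\ref{symbol} improves an estimate at the cost of shrinking its domain. The next lemma restores the domain with no loss in the estimate.

\begin{lemma}\label{patch}
Let $W$ be a normal chart for both $\VV$ and $\VV'$, centered at $z_0$. There is a concentric disk $U\subset W$, depending only on $W$ and $\Sigma$, with the following property. Let $\{O_\beta\}$ be an open cover of $W$, and let $f_\beta$ be flat sections of $\Hom(\VV,\VV')$ over $O_\beta$ such that
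\[
|f_\beta-f_{\beta'}|_z\leq\epsilon\qquad(z\in O_\beta\cap O_{\beta'}).
\]
Then there is a flat section $f$ over $W$ with $|f-f_\beta|_z\leq\epsilon$ for all $z\in U\cap O_\beta$.
\end{lemma}

\begin{proof}
Identify $\VV$ with $\VV'$ over $W$ by matching the sections in Theorem~\ref{model}. This identification is an isometry. We may assume that each $O_\beta$ is connected, so that $f_\beta$ is a constant matrix. Write $f_z$ for any $f_\beta$ with $z\in O_\beta$. The ultrametric inequality gives the following principle.
\begin{itemize}
\item[$(*)$] Let $\nu$ be an ultrametric seminorm with $\nu\leq|\cdot|_w$ at every point $w$ of a path from $z$ to $z'$. Then $\nu(f_z-f_{z'})\leq\epsilon$.
\end{itemize}
The operator norm is the maximum of the norms of the blocks of a matrix. We may therefore construct $f$ one block at a time.

\smallskip
{\sc Case 1:} \emph{Maps between two different blocks.} The values of $\theta$ at the corresponding points of $\pi^{-1}(z_0)$ are different covectors. Choose $z'$ near $z_0$ in a direction on which the covector of the target block exceeds that of the source block. If $U$ is small enough, the same strict inequality holds between all the branches along the segment from any $z\in U$ to $z'$. The norm of every map between the two blocks is then non-decreasing along this segment. Take this block of $f$ to be that of $f_{z'}$, and apply $(*)$ with $\nu=|\cdot|_z$.

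\smallskip
{\sc Case 2:} \emph{Scalars.} On the endomorphisms of a line, the norm is constant, so $(*)$ allows us to use $f_{z_0}$. Since $|2|=1$, the endomorphisms of $P$ are the orthogonal sum of the scalars and the traceless ones. We treat the scalar part in the same way.

\smallskip
{\sc Case 3:} \emph{Traceless endomorphisms of $P$.} Normalize the determinant by $\det(s_1,s_2)=1$. The functions $\ell_k(A)=\det(s_k,As_k)$, $k=1,2,3$, are linear coordinates on this space.

Let $(k,l,m)$ be a cyclic permutation of $(1,2,3)$. In the basis $(s_k,s_l)$, the off-diagonal entries of $A$ are $\ell_k$ and $-\ell_l$, and the diagonal entries are $\pm(\ell_k+\ell_l-\ell_m)/2$. Hence, for $z\in S_k$,
\begin{equation}\label{sl2}
|A|_z=\max\big\{e^{2h(z)}|\ell_k|,\ |\ell_l-\ell_m|,\ e^{-2h(z)}|\ell_l|\big\}.
\end{equation}
Choose $z_k$ in the interior of $S_k$, and take $U$ so small that $h\leq h(z_k)$ on $U$ for each $k$. Define this part of $f$ by $\ell_k(f)=\ell_k(f_{z_k})$, $k=1,2,3$.

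Any $z\in U\cap S_k$ is joined to $z_k$ by a path in $S_k$ on which $h\geq h(z)$. By $(*)$,
\[
e^{2h(z)}|\ell_k(f-f_z)|\leq\epsilon .
\]
Taking $z=z_0$ and all three values of $k$, we obtain $|f-f_{z_0}|_{z_0}\leq\epsilon$.

For general $z\in U\cap S_k$, let $\nu$ be the maximum of the last two terms in \eqref{sl2}. Then $\nu\leq|\cdot|_w$ at every point $w$ of the radius from $z_0$ to $z$. Therefore
\[
\nu(f-f_z)\leq\max\{\nu(f-f_{z_0}),\nu(f_{z_0}-f_z)\}\leq\epsilon .
\]
All three terms of \eqref{sl2} are now bounded by $\epsilon$.
\end{proof}

\subsection{The obstruction class}
By compactness, there are finitely many triples of concentric disks
\[
U_\alpha'\Subset U_\alpha\subset W_\alpha,
\]
with distinct centers, such that the $U_\alpha'$ cover $X$, each $W_\alpha$ is a normal chart for $\VV$ and $\VV'$, and $U_\alpha$ is given by Lemma~\ref{patch}. A branch point lies only in the chart centered at it. Hence
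\[
X_0=\bigcup_{\alpha\neq\beta}\overline{U_\alpha'}\cap\overline{U_\beta'}
\]
contains no branch point. Choose $r$ so small that, for $y\in X_0\cap\overline{U_\alpha'}$, the disk $D(y,2r)$ lies in $U_\alpha$ and the chart $W_\alpha$ provides a splitting over it. This fixes $\kappa$ in \eqref{kappa}.

For an isometric automorphism $\sigma$ of $\K$, let $\VV^\sigma$ be $\VV$ with the same norms and with scalar multiplication $c*v=\sigma^{-1}(c)v$. It is a $\Sigma$-map with the same normal charts. A linear map on $\VV^\sigma$ is a $\sigma$-semilinear map on $\VV$. The choices above thus serve for every $\VV^\sigma$.

A family of flat linear isometries $f_\alpha:\VV|_{U_\alpha}\to\VV'|_{U_\alpha}$ is \emph{$\delta$-compatible} if $|f_\alpha-f_\beta|_z\leq\delta$ at all points of $U_\alpha\cap U_\beta$. Matching normal charts gives a $1$-compatible family.

\begin{proposition}\label{improve}
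Suppose that $\int_\gamma\theta\neq0$ for all non-zero $\gamma\in H_1(\Sigma,\Z)$. Let $f_\alpha:\VV\to\VV'$ be a $\delta$-compatible family, with $0<\delta\leq1$. Then there are a $\delta$-small automorphism $\sigma$ and a $\kappa\delta$-compatible family $\hat f_\alpha:\VV^\sigma\to\VV'$ such that
\begin{equation}\label{close}
|\hat f_\alpha(v)-f_\alpha(v)|_z\leq\delta|v|_z\qquad(z\in U_\alpha).
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathcal G=\Gamma_\delta/\Gamma_{\kappa\delta}$.

\smallskip
{\sc Step 1.} \emph{Define the class.} For $\alpha\neq\beta$, the symbol
\[
c_{\alpha\beta}=[f_\alpha f_\beta^{-1}]
\]
is a locally constant $\mathcal G$-valued function on $\pi^{-1}(U_\alpha'\cap U_\beta')$. Put $c_{\alpha\alpha}=1$. By Lemma~\ref{symbol}(a), this is a \v Cech cocycle for the cover $\{\pi^{-1}(U'_\alpha)\}$ of $\Sigma$. It defines a class
\[
c\in H^1(\Sigma,\mathcal G)=\Hom(H_1(\Sigma,\Z),\mathcal G).
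\]
To evaluate $c$ on a loop, divide the loop into arcs lying in sets $\pi^{-1}(U'_{\alpha_j})$, with consecutive indices distinct. If $p_j$ is the point between the $j$-th arc and the next, the value is $\prod_jc_{\alpha_j\alpha_{j+1}}(p_j)$.

\smallskip
{\sc Step 2.} \emph{Compute the effect of an automorphism.} Let $\sigma$ be $\delta$-small. Let $g_\alpha:\VV^\sigma\to\VV$ be the linear map over $W_\alpha$ that fixes the sections of the normal chart. This is well defined in a branch chart, because the relation $s_1+s_2+s_3=0$ has integer coefficients.

In each splitting provided by the chart, $g_\alpha$ applies $\sigma$ to the coordinates of a vector of $\VV$. So $g_\alpha$ is an isometry and $|g_\alpha v-v|_z\leq\delta|v|_z$. It follows that the family $f_\alpha g_\alpha$ is $\delta$-compatible.

Let $e^\alpha$ and $e^\beta=e^\alpha M$ be splittings over $D(y,2r)$ provided by the two charts. Then $g_\alpha g_\beta^{-1}$ has matrix $\sigma(M)M^{-1}$ in the basis $e^\alpha$. We have
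\[
(f_\alpha g_\alpha)(f_\beta g_\beta)^{-1}=\big(f_\alpha\,g_\alpha g_\beta^{-1}f_\alpha^{-1}\big)\,f_\alpha f_\beta^{-1}.
\]
By Lemma~\ref{symbol}, on the $i$-th sheet the cocycle of the new family is
\[
c_{\alpha\beta}\cdot\sigma(M_{ii})/M_{ii}.
\]

For a loop $\gamma$ divided as in Step 1, let $x_\gamma\in\K^\times$ be the product of the entries $M_{ii}$ at the points $p_j$. It does not depend on $\sigma$. The class $c^\sigma$ of the new family satisfies
\begin{equation}\label{twist}
c^\sigma(\gamma)=c(\gamma)\,\sigma(x_\gamma)/x_\gamma .
\end{equation}
Let $G^\alpha$ be the primitive of $\theta$ attached to $W_\alpha$. By Lemma~\ref{symbol}(b) and Theorem~\ref{model},
\begin{equation}\label{period}
\log|x_\gamma|=\sum_j\big(G^{\alpha_{j+1}}(p_j)-G^{\alpha_j}(p_j)\big)=-\int_\gamma\theta .
\end{equation}

\smallskip
{\sc Step 3.} \emph{Cancel the class.} Let $\gamma_1,\dots,\gamma_b$ be loops that form a basis of $H_1(\Sigma,\Z)$. By \eqref{period} and the hypothesis, the numbers $\log|x_{\gamma_j}|$ are linearly independent over $\Q$. Choose $y_j\in\Gamma_\delta$ representing $c(\gamma_j)^{-1}$. Lemma~\ref{galois} gives a $\delta$-small $\sigma$ with $\sigma(x_{\gamma_j})=y_jx_{\gamma_j}$. By \eqref{twist}, the class $c^\sigma$ is trivial.

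The cocycle of the family $f_\alpha g_\alpha$ therefore has the form $b_\alpha^{-1}b_\beta$, where $b_\alpha:\pi^{-1}(U_\alpha')\to\mathcal G$ is locally constant. Thus $b_\alpha$ has one value for each block of the chart. Lift these values to $\Gamma_\delta$, and let $B_\alpha$ be the automorphism of $\VV'|_{W_\alpha}$ that multiplies each block by the corresponding scalar. It is an isometry within $\delta$ of the identity, and its symbol is $b_\alpha$.

The maps $f_\alpha'=B_\alpha f_\alpha g_\alpha$ have trivial cocycle. By Lemma~\ref{symbol}(a),
\[
|f'_\alpha-f'_\beta|_z\leq\kappa\delta\qquad(z\in U_\alpha'\cap U_\beta').
\]

\smallskip
{\sc Step 4.} \emph{Restore the domains.} Apply Lemma~\ref{patch} to the cover $\{U_\beta'\cap W_\alpha\}_\beta$ of $W_\alpha$. We obtain $\hat f_\alpha$ with
\[
|\hat f_\alpha-f_\beta'|_z\leq\kappa\delta\qquad(z\in U_\alpha\cap U_\beta').
\]
Since $\kappa\delta<1$ and $f'_\beta$ is an isometry, $\hat f_\alpha$ is an isometry on $U_\alpha$. Every point lies in some $U'_\beta$, so the family $\hat f_\alpha$ is $\kappa\delta$-compatible. At a point of $U_\alpha\cap U'_\beta$, consecutive maps in the list $\hat f_\alpha,f'_\beta,f_\beta,f_\alpha$ differ by at most $\delta$. This proves \eqref{close}.
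\end{proof}

\subsection{Conclusion of the uniqueness argument}

\begin{proof}[Proof of Theorem~\ref{Main1}]
By Proposition~\ref{harmonic}, $u$ and $u'$ define $\Sigma$-maps $\VV$ and $\VV'$.

Suppose first that $\theta$ has non-zero period on every non-zero class in $H_1(\Sigma,\Z)$. Start with a $1$-compatible family and apply Proposition~\ref{improve} repeatedly. We obtain automorphisms $\tau_m$ of $\K$ and $\kappa^m$-compatible families of $\tau_m$-semilinear isometries $f_\alpha^{(m)}:\VV\to\VV'$, with
\[
|\tau_{m+1}(x)-\tau_m(x)|\leq\kappa^m|x|,\qquad
|f_\alpha^{(m+1)}(v)-f_\alpha^{(m)}(v)|_z\leq\kappa^m|v|_z .
\]
Since $\K$ is complete, both sequences converge. The limit $\tau$ is an isometric homomorphism of $\K$. It satisfies $|\tau(x)-\tau_1(x)|\leq\kappa|x|$, so it is onto by successive approximation. The limits of the $f_\alpha^{(m)}$ agree on overlaps. They define a flat $\tau$-semilinear isometry of $\VV$ onto $\VV'$.

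On $\tilde X$ this is a semilinear bijection $F$ of $\K^n$ with $u'(z)(Fv)=u(z)(v)$ for all $z$ and $v$. We take $\Psi(N)=N\circ F^{-1}$.

In general, let $\eta$ be a holomorphic $1$-form on $X$. Translating $\Sigma$ by $\eta$ in the fibers of $T^*X$ gives a simple curve $\Sigma_\eta$, whose periods are
\[
\int_\gamma\theta-\re\int_{\pi_*\gamma}\eta .
\]
If $\gamma\neq0$ and $\pi_*\gamma=0$, this number is non-zero by non-resonance. If $\pi_*\gamma\neq0$, it vanishes only for $\eta$ in a real hyperplane. We can thus choose $\eta$ so that no non-zero class has period zero.

Since $|\K^\times|=\R_{>0}$, there is a normed local system $\mathcal L$ of rank one whose non-zero flat sections satisfy $d\log|e|=-\re\eta$. The first case applies to the $\Sigma_\eta$-maps $\VV\otimes\mathcal L$ and $\VV'\otimes\mathcal L$. Trivializing $\mathcal L$ on $\tilde X$ by one flat section gives $F$ as before.
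\end{proof}

\section{Proof of Theorem~\ref{Main2}}\label{wkb}

We construct a $\Sigma$-map from each family, following \cite{parreau2,knps}. Since $\Sigma$ is irreducible, every Higgs bundle with spectral curve $\Sigma$ is stable, and the metrics $h_t$ exist. Such bundles exist in degree $0$: they are direct images of line bundles of the appropriate degree on $\Sigma$. In particular, the construction will show that $\vec d_\Sigma$ is defined.

For $t\geq1$, both families satisfy
\begin{equation}\label{lip}
|\vec d_t(p,q)|\leq Ct\,\mathrm{dist}(p,q).
\end{equation}
This is immediate for (RH). For (H) it follows from Simpson's estimate $|t\varphi|_{h_t}\leq Ct$, see \cite[\S2]{mochizuki}.

\smallskip
{\sc Step 1.} \emph{Pass to a limit.} Let $t_j\to\infty$, and let $\omega$ be a non-principal ultrafilter. For a sequence $a=(a_j)$ of complex numbers with $|a_j|^{1/ct_j}$ bounded, put
\[
|a|=\lim_\omega|a_j|^{1/ct_j}.
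\]
These sequences, modulo those with $|a|=0$, form a field $K$ with a non-Archimedean absolute value. The absolute value is trivial on the constants, so the residue characteristic is zero.

Apply the same construction to sequences $(v_j)$, where $v_j$ is a flat section over $\tilde X$ of the connection with parameter $t_j$. By \eqref{lip}, the resulting $n$-dimensional $K$-vector space does not depend on the point at which the sections are measured. It carries a linear action of $\pi_1X$ and an equivariant family of norms
\[
|v|_p=\lim_\omega|v_j(p)|^{1/ct_j}.
\]
For each $j$, take a basis of flat sections that is orthonormal at $p$ and orthogonal at $q$. These bases define a common orthogonal basis of $|\cdot|_p$ and $|\cdot|_q$. Hence
\begin{equation}\label{ultra}
\vec d(|\cdot|_p,|\cdot|_q)=\lim_\omega\frac{\vec d_{t_j}(p,q)}{ct_j}.
\end{equation}
Extend scalars to a Hahn field. By \eqref{lip} and \eqref{localwkb} we obtain a $\Sigma$-map, which is harmonic by Theorem~\ref{model}.

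\smallskip
{\sc Step 2.} \emph{Identify the limit.} Any two maps obtained in this way, from any bundles, families, sequences and ultrafilters, can be defined over one Hahn field. By Theorem~\ref{Main1} they differ by an automorphism induced by a semilinear bijection. Such an automorphism preserves $\vec d$, because the underlying field automorphism is isometric.

So the right side of \eqref{ultra} always equals $\vec d_\Sigma(p,q)$. Since the sequence $t_j$ and the ultrafilter are arbitrary, $\vec d_t(p,q)/ct$ converges to $\vec d_\Sigma(p,q)$. The convergence is locally uniform by \eqref{lip} and the triangle inequality for the partial sums of $\vec d_t$.

\smallskip
{\sc Step 3.} \emph{Treat the eigenvalues.} Let $g_j$ be the holonomy along $\gamma$ for the parameter $t_j$, and let $g\in GL_n(K)$ be its limit. The eigenvalues of the $g_j$, ordered by modulus, define elements of $K$. These are the roots of the characteristic polynomial of $g$. Thus $\lim_\omega\vec\ell_{t_j}(\gamma)/ct_j$ lists the logarithms of the absolute values of the eigenvalues of $g$.

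By the spectral radius formula, the sum of the first $k$ entries of this vector is
\[
\lim_{m\to\infty}\frac1m\log|\Lambda^kg^m|_p=\lim_{m\to\infty}\frac1mD_k(|\cdot|_p,|\cdot|_{\gamma^mp}).
\]
By Step 2, the right side is the sum of the first $k$ entries of $\lim_m\vec d_\Sigma(p,\gamma^mp)/m$. It does not depend on $t_j$ or $\omega$, and the second assertion follows. \qed

\appendix

\section{Proof of Lemma~\ref{galois}}\label{appA}

Suppose first that $x_j=T^{s_j}$. Write $y_j=a_j\exp(\eta_j)$, with $a_j\in k^\times$ and $|\eta_j|<1$. If $\delta<1$, then $a_j=1$ and $|\eta_j|\leq\delta$.

Choose $\Q$-linear maps $\chi_j:\R\to\Q$ with $\chi_j(s_j)=1$ and $\chi_j(s_i)=0$ for $i\neq j$. Since $k^\times$ is divisible, there is a homomorphism $a:\R\to k^\times$ with $a(s_j)=a_j$. We take it to be trivial if $\delta<1$. Then
\[
\Theta(s)=a(s)\exp\Big(\sum_j\chi_j(s)\eta_j\Big)
\]
is a homomorphism from $\R$ to $\Gamma_\delta$.

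All the $\Theta(s)$ are supported in the monoid generated by the supports of the $\eta_j$. This monoid is well ordered by Neumann's lemma \cite{neumann}. Consequently
\[
\sigma\Big(\sum c_sT^s\Big)=\sum c_s\Theta(s)T^s
\]
is a well-defined isometric field homomorphism. It satisfies $|\sigma(x)-x|\leq\delta|x|$ and $\sigma(x_j)=y_jx_j$. Its image is spherically complete and has the same residue field and value group as $\K$. Hence the image is all of $\K$ \cite{kaplansky}.

In general, put $s_j=-\log|x_j|$. The first case, with $\delta=1$, gives an isometric automorphism $\tau$ with $\tau(T^{s_j})=x_j$. It also gives a $\delta$-small $\sigma_0$ with $\sigma_0(T^{s_j})=\tau^{-1}(y_j)T^{s_j}$. Take $\sigma=\tau\sigma_0\tau^{-1}$. \qed

\section{Almost every curve is non-resonant}\label{appB}

Simple spectral curves form a non-empty Zariski open subset of the Hitchin base, for $GL_n$ or for $SL_n$. Over a small ball in this set, the lattices $\ker\pi_*\subset H_1(\Sigma,\Z)$ are identified with one another. Fix a non-zero element $\gamma$, and consider the holomorphic function $Z_\gamma=\int_\gamma\lambda$ on the ball.

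The symplectic form of $T^*X$ identifies first order deformations of $\Sigma$ with holomorphic $1$-forms on $\Sigma$. Deformations that preserve $\operatorname{tr}\varphi$ correspond to forms with trace zero. Up to sign, the derivative of $Z_\gamma$ is the period of this form on $\gamma$.

Some holomorphic form has non-zero period on $\gamma$. Forms pulled back from $X$ have period zero on $\gamma$, so some form with trace zero has non-zero period. Thus $Z_\gamma$ is not constant, and $\{\re Z_\gamma=0\}$ has measure zero. There are only countably many classes $\gamma$, and countably many balls suffice. Hence the resonant curves form a null set.

\end{document}
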